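# A height formula for twisted Fourier–Jacobi cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Gross–Zagier formula for the twisted Fourier–Jacobi cycles of Z. Zhang, and for the Fourier–Jacobi cycles of Y. Liu, in every odd rank $n\ge 3$ and under local hypotheses. It expresses their Beilinson–Bloch heights through central derivatives of Asai $L$-functions. In particular, if the derivative is non-zero, then the cycle has infinite order in the Chow group. This is one direction of the arithmetic twisted Gan–Gross–Prasad conjecture in these cases.

## 1. Introduction

### 1.1. The arithmetic twisted Gan–Gross–Prasad conjecture

Let $F/F_0$ be a CM extension, $E_0$ a totally real quadratic étale $F_0$-algebra, and $E=E_0\otimes_{F_0}F$. An incoherent totally definite hermitian space $\mathbb V$ of rank $n$ gives groups $H=\mathrm U(\mathbb V)\subset G=\mathrm U(\mathbb V\otimes E_0)$. It also gives Shimura varieties $i:X\to Y$ over $F$, of dimensions $n-1$ and $2n-2$.

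Liu [Liu] showed that the Albanese variety of $X$ is built from CM abelian varieties $A_\mu$, indexed by Hecke characters $\mu$. A map $X\to A_\mu$ defines a *Fourier–Jacobi cycle* on $Y\times A_\mu$. Let $\pi$ be a representation of $G$ with base change $\Pi$ to $\mathrm{GL}_n(\mathbb A_E)$. Liu [Liu, Conjectures 1.4, 1.5], for $E_0=F_0\times F_0$, and Z. Zhang [ZZ, §9], for $E_0$ a field, conjectured that the $\pi$-part of this cycle is governed by
$$L'(1/2,\Pi,\mathrm{As}_{E/F}\otimes\mu).$$
The twisted arithmetic fundamental lemma (AFL) of [ZZ] is the local identity needed at good inert places. We prove the global statement under the hypotheses below.

### 1.2. The height formula

Let $\mathrm{Spl}$ be the set of primes $p$ such that all places of $F_0$ above $p$ split in $F$. Fix finite sets $\Delta\subset\Sigma\subset\mathrm{Spl}$. We assume:

- **(H1)** $n\geq3$ is odd, $F$ contains an imaginary quadratic field, and $\Delta$ contains the primes $\le 2n$ and those ramified in $E$.
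- **(H2)** $\Pi$ is cuspidal and conjugate self-dual (a pair of such representations if $E_0$ is split). Its archimedean components are base changes of the trivial representation of $\mathrm U(n)$. It is unramified outside $\Delta$. It is supercuspidal above three places $w_0,w_1,w_2$ of $F_0$, which split completely in $E$ and have distinct residue characteristics.
- **(H3)** $\mu$ is conjugate symplectic of weight one, has root number $-1$, and is unramified outside $\Sigma$.

Call $\mu$ *$(c,N)$-generic* if, at each place $w$ of $F$ above $\Delta$, its conductor exponent is at most $c$ and $\mu_w(\varpi_w)$ has degree $>N$ over $\mathbb Q$. Here $\varpi_w$ is a fixed uniformizer. The degree condition excludes finitely many values of each $\mu_w(\varpi_w)$.

To a vector $\phi$ in the finite Weil representation we attach cycles $\mathrm{FJ}(\phi)$ on $Y_K\times A_\mu$ and $\mathrm{FJ}^c(\phi)$ on $Y_K\times A_\mu^\vee$ (§5.2). Put
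$$\mathbb I(f,\phi_1,\phi_2)=\langle T(f)_*\mathrm{FJ}(\phi_1),\mathrm{FJ}^c(\phi_2)\rangle,$$
where $T(f)$ is a Hecke correspondence and $\langle\ ,\ \rangle$ is the Beilinson–Bloch–Poincaré height.

Let $\mathbb T$ be the spherical Hecke algebra of $G$ at $\mathrm{Spl}\setminus\Sigma$, and $\lambda_\pi$ its character on $\pi$. By Stone–Weierstrass there are $e_k\in\mathbb T$ converging boundedly and pointwise, on the unitary spectrum, to the indicator function of $\lambda_\pi$. The $\pi$-part of the height is
$$\mathbb I_\pi(f,\phi_1,\phi_2)=\lim_k\mathbb I(e_k*f,\phi_1,\phi_2).$$
If the Hecke action on Chow groups factors through cohomology, as conjectured, this is the height of the $\pi$-components.

**Theorem 1.1.** *Given $\Pi$ and $c$, there are an integer $N$ and a level $K_\Delta$ with the following property. Let $\mu$ be $(c,N)$-generic, and consider levels $K=K_\Delta K^\Delta$ with $K^\Delta$ hyperspecial and standard outside $\Sigma$.*

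1. *All Hecke translates of the Fourier–Jacobi cycles are homologically trivial, and their heights are defined.*
2. *For every regular triple $(f,\phi_1,\phi_2)$ of level $K$ (Definition 2.1), the limit exists and*
$$\mathbb I_\pi(f,\phi_1,\phi_2)=C\cdot\frac{(L^\Sigma)'(1/2,\Pi,\mathrm{As}_{E/F}\otimes\mu)}{L^\Sigma(1,\pi,\mathrm{Ad})}\prod_{w\mid\Sigma}J_w(f,\phi_1,\phi_2).$$
*Here $J_w$ is the local relative character (2.2). The constant $C$ is non-zero and independent of $\Pi$ and of the triple.*
3. *For some such $K$, there is a regular triple with $\prod_wJ_w\ne0$.*

**Theorem 1.2.** *Suppose moreover that $L'(1/2,\Pi,\mathrm{As}_{E/F}\otimes\mu)\neq0$. Then there are $K$ and $\phi$ such that*
$$T(t)_*\mathrm{FJ}(\phi)\neq0\quad\text{in }\mathrm{CH}_{n-1}(Y_K\times A_\mu)^0_{\mathbb C}$$
*for every $t\in\mathbb T$ with $\lambda_\pi(t)\ne0$.*

The functional $\mathrm{FJ}_\epsilon$ of [ZZ] is defined assuming injectivity of the Abel–Jacobi map. Under that assumption, Theorem 1.2 gives $\mathrm{FJ}_\epsilon\neq0$. Our two theorems do not use the assumption.

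**Remark 1.3.** Here are fields satisfying (H1). Let $\beta$ be a totally positive prime element of degree one in $\mathbb Q(\sqrt2)$, with $-\beta$ a square at all places dividing $7\cdot(2n)!$. Take $F_0=\mathbb Q(\sqrt2,\sqrt{7\beta})$, $F=F_0(\sqrt{-7})$, and $E_0=F_0(\sqrt\ell)$ with $\ell$ a large prime split in $\mathbb Q(\sqrt{-7})$.

Generic characters are abundant. Start with $\mu$ satisfying (H3) and the conductor bound. Then a density one set of its anticyclotomic twists at an auxiliary split prime is $(c,N)$-generic.

### 1.3. Earlier work and the method

We know of no earlier case of these height formulas with $n\geq3$. The closest results in high dimension are the arithmetic inner product formula of Li–Liu [LL] and the $p$-adic formula of Disegni–Zhang [DZ] for $\mathrm U(n)\times\mathrm U(n+1)$. We follow the relative trace formula strategy of W. Zhang, as adapted in [Liu] and [ZZ]. Besides the AFL, four things are needed.

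1. The height involves the Poincaré bundle at pairs $(x_1,x_2)\in X\times X$. The reduction proposed in [ZZ, §9] assumes that these pairs lie on the diagonal. We show instead that $x_2$ is a translate of $x_1$ at split primes. For this we use the normal representatives introduced for central values by Wang [Wa] and Lu–Wang–Zhang [LWZ].
2. Liu identified the Poincaré bundle on the diagonal with Kudla's generating series in cohomology. We prove the identity for arithmetic degrees. As in [YZZ], we use test functions that degenerate at two places.
3. At bad places, the genericity of $\mu$ removes all vertical corrections.
4. At infinity we need an arithmetic transfer for the Gaussian of Mihatsch–Sankaran–Yang [MSY]. Qiu [Q2] proved one for $\mathrm U(2)\times\mathrm U(3)$. He reports that Y. Luo has obtained one in every rank, and mentions another proposed proof. We prove the version we need by an induction modelled on [BP] and [WZ]. The passage from the Lie algebra to the group, and the removal of error terms by the local Gan–Gross–Prasad theorem, follow [Q2].

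Like [Liu], we use the endoscopic classification for unitary groups [KMSW].

### 1.4. Further questions

We do not treat even $n$, ramification at non-split places, or non-generic $\mu$. We do not compute $C$, and we do not prove the converse of Theorem 1.2.

Sections 2 and 3 are local. Section 4 treats the analytic distribution, and Sections 5 and 6 the heights. Section 7 compares the two, and Section 8 proves the theorems.

### 1.5. Notations and conventions

- We write $\sigma$ for the involution of $E/F$ and a bar for complex conjugation. Their product has fixed algebra $F'$.
- The quadratic character of $F/F_0$ is $\eta$. We put $\psi=\psi_{\mathbb Q}\circ\mathrm{Tr}$ and use self-dual additive measures. Adeles $\mathbb A$ are those of $F_0$.
- For each CM type we fix $\delta\in F^\times$ with $\bar\delta=-\delta$. Its signs are chosen so that, for $\mu$ of that type, $\mathrm U(n)$ fixes the Gaussian in each archimedean Weil representation.
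- For $v\mid\infty$ put $y_v=2|\delta_v|$, and put $\mathbf q^\xi=\exp(-\pi\sum_{v\mid\infty}y_v\xi_v)$. When Section 3 is applied at $v$, the hermitian form and the variable $u_2$ are multiplied by $y_v$.
- The space $\mathbb V$ is positive definite at infinity. For finite $v\nmid\Delta$, the form $\delta(\ ,\ )$ has a self-dual lattice $\Lambda_v$. The root number of $\mu$ is $\prod_{v\text{ inert}}(-1)^{v(\delta)}$ and $n$ is odd, so $\mathbb V$ is incoherent.
- For $v$ non-split, $V^{(v)}$ is the nearby coherent space. It has signature $(n-1,1)$ at $v$ if $v\mid\infty$. It is anisotropic, since (H1) forces $F_0\ne\mathbb Q$.
- Outside $\Sigma$, levels and vectors are the standard ones attached to $\Lambda_v$, and the levels have volume $1$.
- The representation $\pi$ of $G(\mathbb A_f)$ has base change $\Pi_f$ and is spherical outside $\Delta$. The representation $\Pi$ is tempered [Ca].

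## 2. Weil representations and regular test functions

Let $\rho$ be the Heisenberg representation of $\mathbb V_v$, with
$$\rho(u)\rho(u')=\psi(\mathrm{Tr}_{F/F_0}\delta(u',u))\rho(u+u').$$
Let $\omega$ be the Weil representation of $H_v$ on the same space, defined by $\mu$. At finite places, the map
$$\phi_1\otimes\bar\phi_2\longmapsto\Phi_{\phi_1,\phi_2}(u)=\langle\rho(u)\phi_1,\phi_2\rangle$$
is an equivariant isomorphism $\omega\otimes\bar\omega\cong\mathcal S(\mathbb V_v)$. It sends the standard vector to $1_{\Lambda_v}$. For a coherent space $V$, Poisson summation gives $\theta(\phi_1)\overline{\theta(\phi_2)}=\sum_{u\in V}\Phi_{\phi_1,\phi_2}(u)$, once the theta functional is normalized.

Let $V'$ be the space of pairs $u'=(u_1,u_2)$ of a column and a row of length $n$ over $F_0$. At a place $w$ split in $F$, choose a place above it and identify $H_w=\mathrm{GL}_n(F_{0,w})$ and $\mathbb V_w=V'_w$. Then $\omega$ acts on Schwartz functions of a row $y$, and
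$$\omega(h)\phi(y)=\mu_w(\det h)|\det h|^{1/2}\phi(yh),\qquad \Phi_{\phi_1,\phi_2}(u')=\int\phi_1(y+\delta u_2)\bar\phi_2(y-\delta u_2)\psi(yu_1)\,dy.\tag{2.1}$$
Realize $\pi_w$ in a Whittaker model whose character is trivial on the upper unipotent subgroup $N_n$ of $H_w$, with the Kirillov inner product. Put
$$Z(W,\phi)=\int_{N_n\backslash H_w}W(h)\,\omega(h)\phi(e_n)\,dh,\qquad J_w=\sum_WZ(\pi(f)W,\phi_1)\overline{Z(W,\phi_2)},\tag{2.2}$$
where $W$ runs over an orthonormal basis.

**Definition 2.1.** A triple of pure tensors $(f,\phi_1,\phi_2)$, standard outside $\Sigma$, is *regular* if $f_{w_0}$ is a cusp function and the following hold at $w=w_1,w_2$, where $G_w=H_w\times H_w$.

1. We have $f_w=f_1\otimes1_{U_w}$, where $U_w$ is a compact open subgroup fixing $\phi_1$ and $\phi_2$. The function $f_1$ is bi-$U_w$-invariant and supported on elements with irreducible characteristic polynomial.
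2. The functions $\phi_{1,w},\phi_{2,w}$ have integral zero, and their Fourier transforms have disjoint supports. The function $\phi_{1,w}\otimes\bar\phi_{2,w}$ is supported on linearly independent pairs.

Write $\Phi_w=\Phi_{\phi_{1,w},\phi_{2,w}}$ for $w=w_1,w_2$. Formula (2.1) gives
$$\Phi_w(u_1,0)=\Phi_w(0,u_2)=0.\tag{2.3}$$
Since $n\geq3$, the group $\mathrm{SL}_n$ acts transitively on independent pairs, and it preserves Lebesgue measure. A function of integral zero on this orbit vanishes in the coinvariants. Hence there is a finite sum
$$\Phi_w=\sum_j(h_j-1)\Phi_j,\qquad h_j\in\mathrm{SL}_n(F_{0,w}),\quad\Phi_j(0)=0.\tag{2.4}$$

**Proposition 2.2.** *There is a level $K_\Delta$, as small as we like at $w_1$ and $w_2$, such that Theorem 1.1(3) holds for every $\mu$ with conductor exponents $\le c$ at $\Delta$.*

*Proof.* First let $w\ne w_1,w_2$. Choose $W$ whose restriction to the mirabolic subgroup is supported near $1$ modulo the unipotent subgroup, and $\phi$ supported near $e_n$. This makes $Z(W,\phi)\neq0$ for all $\mu_w$ of bounded conductor. If $K_w$ fixes $W$, then $J_w(1_{K_w},\phi,\phi)>0$. At $w_0$, project $1_{K_w}$ to the Bernstein component of $\pi_w$. For $w\nmid\Delta$, the translates of the spherical vector span $\pi_w$, so $K_w$ can be taken hyperspecial.

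Now let $w=w_1$ or $w_2$, and $\pi_w=\pi_1\boxtimes\pi_2$. Let $P_n$ be the mirabolic subgroup. Up to a constant, $Z(W\otimes W_2,\phi)=\int\phi(y)B_y(W,W_2)\,dy$, where
$$B_{e_nh}(W,W_2)=\int_{N_n\backslash P_n}(WW_2)(ph)\,\mu_w(\det ph)|\det ph|^{-1/2}d_rp.$$
Both Kirillov models consist of all compactly supported functions. So $B_y(W,\cdot)$ is a smooth vector of $\pi_2^\vee$, locally constant in $y$. By Parseval,
$$M_y(W,W'):=\langle B_y(W,\cdot),B_y(W',\cdot)\rangle=\int_{N_n\backslash P_n}(W\bar W')(ph)|\det ph|^{-1}d_rp .$$
The integral of $M_y$ over primitive vectors $y$ is the integral of $W\bar W'$ over $N_n\backslash\mathrm{PGL}_n$. This is a positive multiple of $\langle W,W'\rangle$.

Choose $f_1$ with elliptic regular support and $\mathrm{tr}\,\pi_1(f_1)\ne0$. Then $\sum_WM_y(\pi_1(f_1)W,W)\neq0$ for some $y$. Take $\phi_1,\phi_2$ of integral $1$, concentrated near two independent vectors close to $y$. For $U_w$ small, $J_w$ is a positive multiple of this sum.

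Replace each $\phi_i(y)$ by $\phi_i(\varpi y)-q_w^n\phi_i(y)$. The integrals become zero. The functional $Z$ is multiplied by a non-zero scalar, since the central characters are unitary. The Fourier transforms now vanish near $0$, so dilating $\phi_2$ separates their supports. Finally shrink $U_w$. All these choices are uniform for $\mu_w$ of bounded conductor. ∎

## 3. Arithmetic transfer at archimedean places

### 3.1. The Lie algebra

In this subsection $n\geq1$ is arbitrary. Let $x=(m,u)\in\mathfrak{gl}_n(\mathbb R)\times V'_{\mathbb R}$, and put $q(u)=u_2u_1$. We call $x$ *regular semisimple* if $\det(u_2m^{i+j}u_1)_{0\le i,j<n}\neq0$.

Such an $x$ matches a unique hermitian space $V$ with a self-adjoint $m$ and a vector $u$. Matching means equality of characteristic polynomials and $u_2m^iu_1=(m^iu,u)$. Let $(n-r,r)$ be the signature of $V$, and put $\kappa(x)=\mathrm{sgn}\det(m^iu_1)_{0\le i<n}$.

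Give $\mathfrak{gl}_n$ the quadratic form $\frac12\mathrm{tr}\,m^2$. Let $\mathcal P$ be the space of positive definite matrices. Each $h\in\mathcal P$ defines maximal negative subspaces of $\mathfrak{gl}_n$ and $V'$, namely the $h$-skew matrices and $\{hu_1=-u_2^t\}$. These form Euclidean bundles with connection, of total rank $\dim\mathcal P$. Orthogonal projection gives sections $m^-$ and $u^-$.

Let $\tau(m),\tau(u)$ be the pullbacks of the Mathai–Quillen Thom forms with Gaussian $e^{-2\pi|\cdot|^2}$. Their transgressions $\tau'$ satisfy $t\partial_t\tau(\sqrt t\,\cdot)=d\tau'(\sqrt t\,\cdot)$.

For $r=1$, let $D$ be the ball of negative lines $\zeta\subset V$. Then $m$ and $u$ give holomorphic sections of $\mathrm{Hom}(\zeta,V/\zeta)$ and $\zeta^\vee$. To a section $a$ of a hermitian bundle of rank $d$, [BGS, §3] and [GS, §2] attach forms $\varphi(a)$ and $\nu(a)$, of types $(d,d)$ and $(d-1,d-1)$. For $a$ transverse to zero, they satisfy
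$$t\partial_t\varphi(\sqrt ta)=-dd^c\nu(\sqrt ta),\qquad \mathfrak g(a):=\int_1^\infty\nu(\sqrt ta)\frac{dt}t,\qquad dd^c\mathfrak g(a)+\delta_{a=0}=\varphi(a),$$
and $\mathfrak g(a)$ has conormal wave front set. In rank one, $\nu(a)=e^{-2\pi|a|^2}$. For orthogonal sums, $\nu(a\oplus b)=\nu(a)\varphi(b)+\varphi(a)\nu(b)$.

We use two facts.

**Weight.** The forms $e^{-\pi q}\tau(u)$ and $e^{-\pi q}\varphi(u)$ are Kudla–Millson forms ([Br], [GS]), so they have weight $n$ [KM]. That is, they are eigenfunctions of $\mathcal H=\pi q-\square/\pi$ with eigenvalue $n$. Here $\square=\sum\partial_{u_{1,i}}\partial_{u_{2,i}}$, respectively $\sum\pm\partial_{u_i}\partial_{\bar u_i}$.

**Domination.** Let $\|u\|_h^2=q(u)+2|u^-|^2$. The mass of $e^{-\pi q(u)}\tau(\sqrt tu)$ on the unit ball around $h$ is $O(e^{-\epsilon\|u\|_h^2})$, uniformly in $h$, $u$ and $t\geq1$.

Indeed, the coefficients of $\tau(\sqrt tu)$ are $O((1+\sqrt t\|u\|)^ne^{-2\pi t|u^-|^2})$. By transversality and compactness of the unit sphere, the set $\{|u^-|\le\lambda\|u\|\}$ has volume $O(\lambda^n)$ in the ball. So the factor $e^{-\pi t|u^-|^2/2}$ already bounds the mass. The remaining factor is at most $e^{-\pi\|u\|^2/2}$.

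The same argument applies to $\varphi(u)$. If $m$ is fixed with distinct eigenvalues, then $m^-$ is transverse to zero and $|m^-|$ is proper modulo the centralizer. So analogous bounds hold for $\tau(\sqrt tm)$ and $t\,\nu(\sqrt tm)$. For regular semisimple $x$, the norm $\|x\|_h$ grows exponentially with the distance. These bounds justify the limits and the uses of Stokes' theorem below.

For $m$ with distinct eigenvalues, put
$$I^{\rm GL}(x)=\kappa(x)\int_{\mathcal P}\tau(m)\tau(u)\log\det h,\qquad I^{\rm U}(x)=\mathfrak g(u)(\zeta_m)+\int_D\mathfrak g(m)\varphi(u).$$
Here $\zeta_m$ is the negative eigenline of $m$; the term is omitted if there is none. Put $I^{\rm U}=0$ if $r\ne1$.

**Proposition 3.1.** *For a suitable orientation, $\kappa(x)\int_{\mathcal P}\tau(m)\tau(u)$ is $1$ if $r=0$ and $0$ otherwise. If $r\geq1$, then $I^{\rm GL}(x)=I^{\rm U}(x)$.*

*Proof.* Put $\mathrm{Diff}=I^{\rm GL}-I^{\rm U}$. Let $\nabla_m$ and $\nabla_u$ be the operators $-t\partial_t|_{t=1}$ for the scalings $\sqrt tm$ and $\sqrt tu$. By Stokes,
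$$\nabla_mI^{\rm GL}=\kappa\int d\log\det h\wedge\tau'(m)\tau(u),\qquad\nabla_mI^{\rm U}=\int\nu(m)\varphi(u),\qquad\nabla_uI^{\rm U}=\int\varphi(m)\nu(u),\tag{3.1}$$
and similarly for $\nabla_uI^{\rm GL}$. These are continuous functions of the regular semisimple orbit. We show by induction on $n$ that $\nabla_m\mathrm{Diff}=\nabla_u\mathrm{Diff}=0$.

*Step 1: the limit in $m$.* For $n=1$ we have $\tau(u)=\sqrt2e^{-2\pi a^2}da$, with $a=(h^{1/2}u_1-h^{-1/2}u_2)/2$. If $\xi=u_1u_2>0$, then $\kappa\int\tau=1$ and $I^{\rm GL}=\log(u_2/u_1)$. If $\xi<0$, then $\int\tau=0$ and
$$\nabla_uI^{\rm GL}=\sqrt{2|\xi|}\int_{\mathbb R}e^{-2\pi|\xi|\cosh^2b}\cosh b\,db=e^{-2\pi|\xi|}.$$
So in this case $I^{\rm GL}=\int_1^\infty e^{-2\pi t|\xi|}dt/t$.

For general $n$, replace $m$ by $\sqrt tm$ and let $t\to\infty$. If $m$ has a non-real eigenvalue, then $m^-$ has no zero and all the limits vanish. If $m$ is real diagonal, then $\tau(\sqrt tm)$ tends to the current of diagonal matrices $h$. On these, $\tau(u)$ is a product of $n$ rank one forms. Moreover $r$ is the number of negative $\xi_i=u_{1,i}u_{2,i}$.

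The integral $\int\tau(\sqrt tm)\tau(u)$ does not depend on $t$, so the first assertion follows. We also find that $\mathrm{Diff}(\sqrt tm,u)$ tends to $0$ if $r\geq1$, and to $\sum\log(u_{2,i}/u_{1,i})$ if $r=0$. Both limits are invariant under scaling of $u$.

Hence $\nabla_m\mathrm{Diff}=0$ implies both the proposition and $\nabla_u\mathrm{Diff}=0$. For $n=1$ it holds trivially.

*Step 2: the limit in $u$.* Let $n\geq2$. We claim that $(\nabla_m\mathrm{Diff})(m,\sqrt tu)\to0$ if $q(u)\ne0$. If $q(u)<0$, then $u^-$ has no zero and the claim is clear.

If $q(u)>0$, conjugate so that $u_1=u_2^t\in\mathbb R_{>0}e_n$. Write $m=\begin{pmatrix}m^\flat&b\\c&d\end{pmatrix}$. Then $x^\flat=(m^\flat,(b,c))$ is regular semisimple of rank $n-1$, with the same $r$. The zero loci of $u^-$ are the spaces $\mathcal P^\flat$ and $D^\flat$ of rank $n-1$. On them, the bundle and section attached to $m$ split orthogonally into those attached to $x^\flat$.

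By (3.1), the limit is $(\nabla_m+\nabla_u)\mathrm{Diff}(x^\flat)$. The orientation sign in this formula is independent of $x$, and it equals $+1$ by the same limit applied to $\kappa\int\tau(m)\tau(u)$. The limit vanishes by induction.

*Step 3: the weight.* Fix $m$ with distinct eigenvalues, and put
$$c_t(u)=e^{-\pi q(u)}(\nabla_m\mathrm{Diff})(m,\sqrt tu).$$
View it as a function of the linear form $\xi:b\mapsto u_2bu_1$ on $\mathbb R[m]$. Integrate first over the conjugacy classes of $m$. This exhibits $c_t$ as a finite sum of orbital integrals of Schwartz functions of $u$, for the centralizer tori.

On such orbital integrals $\mathcal H$ acts by a differential operator in $\xi$. This operator is the same on the two sides, and it is symmetric in $L^2(d\xi)$. Both facts are checked one factor of $\mathbb R[m]$ at a time.

- For a real factor, $\square$ acts by $\partial_\xi\xi\partial_\xi$. The orbital integrals, for $\mathrm U(1)$ and for $\mathbb R^\times$ with the sign character, are Schwartz on each closed half-line. So there are no boundary terms.
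- For a complex factor, both sides give the same action of $\mathbb C^\times$ on $\mathbb C^2$. Symmetry follows by unfolding.

The weight identity, rescaled by $t$, reads
$$(\mathcal H-n)c_t=-2t(t-1)\,\partial_tc_t .$$
So $\mathcal Hc_1=nc_1$, and $\langle c_t,c_1\rangle$ is constant for $t\geq1$.

The functions $c_t$ are dominated by the orbital integral of a fixed Gaussian, which decays rapidly and has only logarithmic singularities. They tend to $0$ almost everywhere by Step 2. Thus $\|c_1\|^2=\lim\langle c_t,c_1\rangle=0$. ∎

### 3.2. The group

Let $n\ge3$ be odd again, and let $S'=\{s\in\mathrm{GL}_n(F'):s\bar s=1\}$. Regular semisimplicity and matching for pairs $(s,u')\in S'\times V'$ are defined as above. Fix $j\in F'^\times$ with $\bar j=-j$. At every place, define the transfer factor
$$\kappa_v(s,u')=\eta_v\Big(j^{n(n-1)/2}\det(s)^{-(n-1)/2}\det(s^iu_1)_{0\le i<n}\Big).\tag{3.2}$$
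The argument of $\eta_v$ lies in $F_{0,v}$, so the product formula holds.

Let $\mathfrak g_D$ be a $\mathrm U(n-1,1)$-invariant Green form for the diagonal of $D\times D$. We take it locally integrable, with conormal wave front set, and supported within bounded distance of the diagonal. For example, cut off $\mathfrak g(a)$ for the tautological section $a$ of $\mathrm{Hom}(\zeta',V/\zeta)$.

A *Schwartz family* is an equivariant family $\beta(s)$ of smooth forms on $D$, indexed by $s\in\mathrm U(n-1,1)$, whose value at a base point is a Schwartz function of $s$.

**Proposition 3.2.** *There are $\Psi'\in\mathcal S(S'(\mathbb R)\times V'_{\mathbb R})$ and a Schwartz family $\beta$ with the following property. Put $\mathfrak b(s)(\zeta)=\mathfrak g_D(\zeta,s\zeta)-\beta(s)(\zeta)$. Let $(s,u')$ be regular semisimple, with $s$ having distinct eigenvalues, and put*
$$O(z)=\kappa(s,u')\int_{\mathrm{GL}_n(\mathbb R)}\Psi'(g^{-1}sg,g^{-1}u_1,u_2g)\,\eta(\det g)|\det g|^{2z}dg.$$
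*Then $O(0)=e^{-\pi q}$ if $r=0$, and $O(0)=0$ otherwise. If $r\geq2$, then $O'(0)=0$. If $r=1$, then*
$$-O'(0)=e^{-\pi q}\Big(\mathfrak g(u)(\zeta_s)+\int_D\mathfrak b(s)\varphi(u)\Big).$$

*Proof.* Use the Cayley charts $s=a(1+im_a)(1-im_a)^{-1}$, with $|a|=1$. In each chart, the argument of $\eta$ in (3.2) is
$$(2ij)^{n(n-1)/2}\,|\det(1+im_a)|^{1-n}\det(m_a^ku_1)_{0\le k<n}.$$
So the two transfer factors agree up to a fixed sign.

Choose finitely many smooth functions $\rho_a$ of the characteristic polynomial, each compactly supported in its chart. We require their sum to be $1$ on $\mathrm U(n)$, and on all $s$ with $\mathfrak g_D(\cdot,s\,\cdot)\ne0$. Let $\Psi'$ be the suitably normalized value at $h=1$ of $\sum_a\rho_a(s)e^{-\pi q}\tau(m_a)\tau(u')$. Proposition 3.1 gives all the assertions, with $\sum\rho_a\mathfrak g(m_a)$ in place of $\mathfrak b$.

Now let $s$ vary in $\mathrm{GL}(V)$, with $s\zeta\in D$ and $s+a$ invertible. On this complex manifold of pairs $(s,\zeta)$, both $\mathfrak g_D(\zeta,s\zeta)$ and $\mathfrak g(m_a)$ are Green currents for the submanifold $\{s\zeta=\zeta\}$. Their difference $c$ is invariant and has conormal wave front set, and $dd^cc$ is smooth.

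The group $\mathrm U(n-1,1)$ acts properly, so there is an invariant hermitian metric. The elliptic Aeppli Laplacian $\Delta_A$ [Sch] is the sum of $(\partial\bar\partial)^*\partial\bar\partial$ and of terms that begin with $\partial$ or $\bar\partial$ and end with $\partial^*$ or $\bar\partial^*$.

Solve $\Delta_Ac'\equiv c$ modulo smooth forms. Local solutions are unique modulo smooth forms, so patching and averaging give an invariant $c'$. The current $c''=(\partial\bar\partial)^*\partial\bar\partial c'$ is killed by $\partial^*$ and $\bar\partial^*$, and $\partial\bar\partial c''$ is smooth. Hence $c''$ is smooth. Therefore
$$c=\beta_a+\partial b+\bar\partial b',$$
where all terms are invariant, $\beta_a$ is smooth, and $b,b'$ have conormal wave front sets.

Cut off $b$ and $b'$ so that they are supported where $|m_a^-|\le1$. For unitary $s\in\mathrm{supp}\,\rho_a$ and fixed $\zeta$, we then have $\beta_a=-\mathfrak g(m_a)$ outside a compact set. So $\beta=\sum\rho_a\beta_a$ is a Schwartz family.

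If $s$ has distinct eigenvalues, the slice $\{s\}\times D$ is transverse to $\{s\zeta=\zeta\}$. Restrict to this slice, multiply by the closed form $\varphi(u)$, and apply Stokes. ∎

## 4. Twisted orbits and the analytic distribution

In Sections 4–7 we fix a regular triple and $t\in\mathbb T$, and write $f$ for $t*f$.

### 4.1. Representatives

Consider monic $\alpha\in F'[X]$ of degree $n$ with $\alpha(0)X^n\bar\alpha(1/X)=\alpha(X)$. We always require $\alpha$ to be integral outside $\mathrm{Spl}$ and irreducible at $w_1$.

Extend $\sigma$ and the bar to $E[X]/\alpha$ by $X\mapsto X^{-1}$. The $\sigma$-invariants form a field $B$ of degree $n$ over $F$. The invariants of both involutions form a field $B_0$. Let $T$ be the norm one torus of $B/B_0$. The equations
$$P\bar P=1,\qquad P=X\sigma(P)\qquad(P\in E[X]/\alpha)$$
define a $T$-torsor over $F_0$. At places split in $E_0$ it has the *standard* point $(X,1)$.

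For a hermitian space $V$, let $S_\alpha$ be the variety of $s\in\mathrm U(V\otimes E_0)$ with $s\sigma(s)=1$ and characteristic polynomial $\alpha$. For such $s$, the element $\gamma=P(s)$ is unitary and $\gamma\sigma(\gamma)^{-1}=s$. At places split in $E_0$, we identify $s=(s_1,s_1^{-1})$ with $s_1$.

Call an adelic point $P$ *good* if:

- $P_p\in(O_{E,p}[X]/\alpha)^\times$ for all $p\notin\mathrm{Spl}$;
- at $w=w_1,w_2$, we have $P(s)\in(s_1,1)(U_w\times U_w)$ whenever $s_1\in\mathrm{supp}f_1$.

The second condition holds near the standard point.

**Lemma 4.1.** *Good rational points exist, and they are dense in the archimedean points.*

*Proof.* For $p\notin\mathrm{Spl}$, the same equations over $O_{E,p}[X]/\alpha$ define a torsor under a smooth connected group. It has a point by Lang's theorem. At places above $\mathrm{Spl}$ there is a point by Hilbert 90. At infinity there is the standard point. The Hasse norm theorem for $B/B_0$ now gives a rational point.

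It remains to show that $T(F_0)T(\mathbb A_{\mathrm{Spl}}^{w_1w_2})$ is dense in $T(\mathbb A)$. A character trivial on this subgroup gives, through $b\mapsto b/\bar b$, a Hecke character of $B$. Almost every degree one prime of $B$ lies above $\mathrm{Spl}$, because $F$ contains an imaginary quadratic field. So this Hecke character is trivial. ∎

For good $P$, define a test function on $(S_\alpha\times\mathbb V)(\mathbb A_f)$ by
$$\Psi_P(s,u)=\int_{H(\mathbb A_f)}f(P(s)h)\,\Phi_{\phi_1,\omega(h)\phi_2}(u)\,dh.\tag{4.1}$$
At $w_1$ and $w_2$, its component is a multiple of $f_1(s_1)\Phi_w(u)$. Outside $\mathrm{Spl}$, its component is $1_{K_v}(s)1_{\Lambda_v}(u)$. Indeed, if $P(s)h\in K_v$, then $s\in K_v$; hence $P(s)\in K_v$ and $h\in K_v$.

Put $O_v(s,u)=\int_{H_v}\Psi_{P,v}(h^{-1}sh,h^{-1}u)\,dh$ for finite $v$, and $O_v(s,u)=e^{-\pi y_v(u,u)}$ for $v\mid\infty$.

### 4.2. Local comparison

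Let $S^+=\{y\in\mathrm{GL}_n(E):y\bar y=1\}\cong\mathrm{GL}_n(E)/\mathrm{GL}_n(E_0)$ and $H_1=\mathrm{Res}_{F/F_0}\mathrm{GL}_n$. For a Schwartz function $\mathbf F$ of $y\in S^+$ and a row $x\in F^n$, put
$$(h\mathbf F)(y,x)=\mu(\det h)|\det h|_F^{1/2}\,\mathbf F(h^{-1}y\bar h,xh),\qquad\mathbf F^\dagger(y,u')=\int\mathbf F(y,x_0+\delta u_2)\psi(x_0u_1)\,dx_0,$$
where $x_0$ runs over rows with entries in $F_0$. We choose $\mathbf F=\otimes\mathbf F_v$ as follows.

- At a place split in $F$, we have $S^+_v=G_v$, and $\mathbf F_v=f_v\otimes\phi_1\otimes\bar\phi_2$.
- At an inert place, $\mathbf F_v$ is the indicator function of the integral points.
- At infinity, $S_v^+=S'_v\times S'_v$, and the second factor is $\mathrm{GL}_n(\mathbb C)/\mathrm{GL}_n(\mathbb R)$. Let $\mathbf F_0^\dagger$ be the product of $\Psi'(y_1,u')$ and the Dirac mass at $y_2=1$. Put $\mathbf F_v=\int b(h)\,h\mathbf F_0\,dh$, for a fixed $b\in C_c^\infty(\mathrm{GL}_n(\mathbb C))$ of integral $1$. This is a Schwartz function.

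For $(s,u')\in S'\times V'$ regular semisimple with characteristic polynomial $\alpha$, put
$$\mathrm{Orb}_v(z)=\kappa_v(s,u')\int_{H_{1,v}}(h\mathbf F_v)^\dagger(P(s),u')\,|\det h|_F^z\,dh.$$

At an inert place $v$, let $\mathcal N$ be the unitary Rapoport–Zink space, with Kudla–Rapoport divisors $\mathcal Z(u)$. Let $\mathcal N_G$ be $\mathcal N\times\mathcal N$ if $v$ splits in $E_0$, and the space $\mathcal N^{\rm GL}$ of [ZZ] otherwise. We use the following known result. See [BP], [WZ], [MZ] when $v$ splits in $E_0$, and [Wa], [ZZ, §§3–4] otherwise.

**Theorem 4.2 (fundamental lemma and AFL).** *Let $(s,u')$ be regular semisimple, with $\det s$ a unit. Let it match $(s,u)$ in a hermitian space $V$ over $F_v$. Put*
$$O(z)=(-1)^{v(\det(s^iu_1))}\int\eta(\det g)|\det g|^{2z}dg,$$
*the integral being over the $g\in\mathrm{GL}_n(F_{0,v})$ with $(g^{-1}sg,g^{-1}u_1,u_2g)$ integral. If $V$ has a self-dual lattice $\Lambda$, then $O(0)$ is the orbital integral of $1_{K_v}\otimes1_\Lambda$ at $(s,u)$. Otherwise $O(0)=0$ and*
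$$-O'(0)=\mathrm{Int}_v(s,u)\log q_v^2,\qquad\mathrm{Int}_v(s,u)=\chi(\mathcal N_G,\mathcal O_{\gamma\mathcal N}\otimes^{\mathbb L}\mathcal O_{\mathcal Z(u)}),$$
*where $\gamma\sigma(\gamma)^{-1}=s$.*

We apply it after multiplying the hermitian form and $u_2$ by $\varpi_v^{v(\delta)}$.

**Proposition 4.3.** *Let $P$ be good, and standard at infinity. Let $(s,u')$ match $(s,u)$ in $V_v$. The following hold after multiplying $\mathrm{Orb}_v$ by a sign, which depends only on $v$ and is almost always $1$.*

1. *$\mathrm{Orb}_v(0)=O_v(s,u)$ if $V_v\cong\mathbb V_v$, and $\mathrm{Orb}_v(0)=0$ otherwise.*
2. *If $V_v\not\cong\mathbb V_v$, then $\mathrm{Orb}_v'(0)$ is the derivative $O'(0)$ of Theorem 4.2 or Proposition 3.2.*

*Proof.* At a split place, write $h=(h_1,h_1h')$ and use (2.1) and (4.1).

At an inert place, suppose that $h^{-1}P(s)\bar h$ is integral. Then so is $h^{-1}sh$. Hence $h^{-1}P(s)h$ and $h^{-1}\bar h$ are invertible integral matrices. Thus $h\in\mathrm{GL}_n(F_{0,v})\mathrm{GL}_n(O_{F_v})$, and the integral is that of Theorem 4.2.

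At infinity, the integral is that of Proposition 3.2 multiplied by $\int b(h)|\det h|_F^{-z}dh$. ∎

### 4.3. The distribution

Put
$$\mathbb J(z)=\int_{H_1(F_0)\backslash H_1(\mathbb A)}\sum_{y\in S^+(F_0)}\sum_{x\in F^n}(h\mathbf F)(y,x)\,|\det h|_F^z\,dh.$$
Group the $y$ by the characteristic polynomial $\alpha$ of $y\sigma(y)^{-1}$. The polynomials that occur are as in §4.1. They are finite in number, since they are rational and lie in a compact adelic set.

Fix $s\in S'(F_0)$ with polynomial $\alpha$, and a rational point $P$. After acting on $y$ by $H_1(F_0)$, we may assume $y\sigma(y)^{-1}=s$. The identity $y\bar sy^{-1}=s^{-1}$ then shows that $y$ commutes with $s$. Thus $y\in P(s)T(F_0)$. By Hilbert 90, these $y$ form a single orbit, with stabilizer $B_0^\times$. So $\mathbb J(z)=\sum_\alpha\mathbb J_\alpha(P,z)$, where
$$\mathbb J_\alpha(P,z)=\int_{B_0^\times\backslash H_1(\mathbb A)}\sum_{x\in F^n}(h\mathbf F)(P(s),x)\,|\det h|^z_F\,dh.$$

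This expression makes sense for good adelic $P$. By Hilbert 90 again, it is unchanged if $P$ is multiplied by an element of $T(F_0)$. Poisson summation turns the inner sum into a sum over $u'\in V'(F_0)$. By (2.3), only $u_1\neq0\neq u_2$ contribute. These pairs are regular semisimple, as $B_0$ is a field. Hence
$$\mathbb J_\alpha(P,z)=\sum_{u'\bmod B_0^\times}\prod_v\mathrm{Orb}_v(z).\tag{4.2}$$

For convergence, note that the orbit of $P(s)$ is closed. So it suffices to bound
$$\int_{B_0^\times\backslash\mathbb A_{B_0}^\times}\sum_{u_1,u_2\neq0}|\Phi(b^{-1}u_1,u_2b)|\,|b|^{2\mathrm{Re}\,z}\,db$$
by a Schwartz seminorm of $\Phi$. The sum decays rapidly as $|b|$ tends to $0$ or to $\infty$. Thus (4.2) converges absolutely and is entire in $z$. Moreover $\mathbb J_\alpha'(P,0)$ is continuous in $P_\infty$.

## 5. Twisted Fourier–Jacobi cycles and their heights

### 5.1. Integral models

We use levels $U\subset H(\mathbb A_f)$ that are standard outside $\mathrm{Spl}$ and small at $w_1,w_2$. Cycles and integrals on $X_U$ are multiplied by $\mathrm{vol}(U)$. At a place $v\mid\infty$, the varieties $X$ and $Y$ are uniformized by $V^{(v)}$.

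Fix a CM type and a CM abelian variety $A_0$. After a base extension, $X_U$ parametrizes polarized abelian varieties $\mathsf A$ of dimension $n[F_0:\mathbb Q]$, with $F$-action and level structure. The map $i$ is $\mathsf A\mapsto\mathsf A\otimes E_0$. We use the following facts from [HT, Chapter III], [RSZ], [Q1] and [ZZ, §§6–7].

- Outside $\mathrm{Spl}$, the varieties $X_U$ and $Y_K$ have smooth projective models. At inert places, their basic loci are uniformized by $\mathcal N\subset\mathcal N_G$.
- At $w\mid p\in\mathrm{Spl}$, take a $p$-ordinary CM type. Then $\mathsf A[p^\infty]$ is a product of étale groups, one group of dimension one, and their duals. Drinfeld level structures give regular projective models of $X_U$ for a cofinal set of $U$. Transition maps and translations are finite flat, and étale in $U^p$. The model of maximal level at $p$ is smooth.

We denote the resulting regular models by $\mathcal X_U$.

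Let $b:X_U\to A_\mu$ be a morphism, with $\det U$ small where $\mu$ ramifies. By the reciprocity law on components, $A_\mu$ has good reduction over the field of definition of each geometric component of $X_U$. Rational sections of an abelian scheme over a regular base extend. So $b$ extends over $\mathcal X_U$.

### 5.2. The cycles

Let $\Omega(\mu)$ be the space of morphisms $X\to A_\mu$, normalized by the Hodge class and tensored with $\mathbb C$ over the CM field of $A_\mu$. We use the following results of [Liu, Theorem 1.1, §4.2, Appendix D], valid for $n\geq3$.

At each complex place, $H^1(X,\mathbb C)$ is a multiplicity free sum of theta lifts $\omega(\mu',\epsilon',\chi)$ of finite order characters $\chi$ of $\mathrm U(1)$, with $\mu'$ of weight one. Pullback of an eigenclass in $H^1(A_\mu)$ identifies $\Omega(\mu)$ with the sum of those with $\mu'=\mu$. The same holds for $A_\mu^\vee$ and the conjugate character.

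For $v\mid\infty$, let $\theta_v(\phi)$ be the harmonic theta $1$-form attached to $\phi$. It is built from the Fock vectors of degree one in the positive variables at $v$, and from Gaussians at the other real places. The Heisenberg coefficients of those Fock vectors are $(\delta_{jk}-2\pi u_j\bar u_k)e^{-\pi\|u\|^2}$. Up to a constant, these are the coefficients of $e^{-\pi q}\varphi(u)$; compare [BMM]. So there is a constant multiple $\theta_v^c$ of $\bar\theta_v$ such that
$$\theta_v(\phi_1)\wedge\theta_v^c(\phi_2)=\sum_{u\in V^{(v)}}\Phi_{\phi_1,\phi_2}(h^{-1}u)\,\mathbf q^{(u,u)}\varphi(u)\quad\text{on }X.\tag{5.1}$$

Define equivariant maps $\phi\mapsto[\phi]$ and $\phi\mapsto[\phi]^c$, with values in maps to $A_\mu$ and to $A_\mu^\vee$. We require that, at one place $v_0\mid\infty$, they pull back fixed eigenclasses to $\theta_{v_0}(\phi)$ and $\theta^c_{v_0}(\phi)$. The two eigenclasses are chosen dual with respect to the Poincaré class.

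Let $\bar{\mathcal Q}$ be the pullback to $X\times X$, by $([\phi_1],[\phi_2]^c)$, of the Poincaré bundle with its canonical metrics. Its restriction to the diagonal extends to an equivariant linear map
$$\mathcal S(\mathbb V_f)^U\to\widehat{\mathrm{Pic}}(\mathcal X_U)_{\mathbb C},\qquad\Phi\mapsto\bar{\mathcal Q}(\Phi).$$

**Lemma 5.1.** *At every $v\mid\infty$, the curvature of $\bar{\mathcal Q}$ is $\theta_v(\phi_1)\boxtimes\theta_v^c(\phi_2)$.*

*Proof.* By multiplicity one, the two forms are proportional on each pair of irreducible summands. They agree at $v_0$.

The class of (5.1) is $\sum_\xi Z(\xi,\Phi)\mathbf q^\xi$. Here $Z(\xi,\Phi)$ is Kudla's special divisor for $\xi\neq0$, and a multiple of the canonical class for $\xi=0$. These classes are defined over $F$. So the series equals $\mathcal Q(\Phi)$ in the Néron–Severi group, and the two forms have the same class on the diagonal at every $v$.

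It remains to see that this class is non-zero on each pair of summands. We have $\dim X\geq2$, and $\mathrm U(V^{(v)})(F_0)$ is dense in $\mathrm U(n-1,1)$. So the two summands contain forms $a,b$ with $a\wedge b\neq0$. Then $a\wedge\bar b\wedge b\wedge\bar a$ has non-zero integral against a power of the Kähler form. Hence $[a\wedge\bar b]\ne0$. ∎

Choose $\mathrm{pr}=\sum c_k[k]_*$ with $\sum c_kk^j=\delta_{j1}$ for all $j$ in a sufficiently large range $0\le j\le j_0$. It projects the homology of $A_\mu$ onto $H_1$. It sends the graph of a morphism to its Pontryagin logarithm, which is additive in the morphism [Kü]. Put
$$\mathrm{FJ}(\phi)=\mathrm{pr}\,(i,[\phi])_*X,\qquad\mathrm{FJ}^c(\phi)=\mathrm{pr}\,(i,[\phi]^c)_*X.$$
Let $T(f)=\sum_{g\in K\backslash G(\mathbb A_f)/K}f(g)T_g$, where $T_g=\{(yK,ygK)\}$.

### 5.3. Existence of the height

**Proposition 5.2.** *Let $N$ be large in terms of $c$ and $K_\Delta$, and let $\mu$ be $(c,N)$-generic. Let $z$ be a Hecke translate of $\mathrm{pr}\,(i,b)_*X_U$, for any $U$ and any $b:X_U\to A_\mu$. Then $z$ is homologically trivial. At each finite place, its pullback to a regular alteration has an extension which is homologically trivial on every component of the special fibre. The same holds for $A_\mu^\vee$.*

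*Proof.* Up to isomorphism, $Y_K$ depends only on $K_\Delta$ and the CM type.

Let $w\mid\Delta$. Fix a finite extension $L/F_w$ over which all characters of conductor $\le c$ become unramified. Let $\mathcal Y$ be the normalization of a Siegel moduli space in $Y_{K,L}$. Enlarging $L$, choose a strictly semistable alteration $\mathcal Y'\to\mathcal Y$ [dJ], with special components $Y'_j$. None of these choices depends on $\mu$.

Over $L$, the variety $A_\mu$ extends to an abelian scheme $\mathcal A$. Pull back the unprojected cycle to $\mathcal Y'_L\times A_\mu$, take its closure, and apply $\mathrm{pr}$. On the $j$-th component, the class of the result is a Frobenius-equivariant map
$$H^1(\mathcal A_{\bar k})\to H^{2n-1}(Y'_{j,\bar k})(n-1).$$
The class of $z$ is a similar map to $H^{2n-1}(Y_{\bar L})(n-1)$.

The targets have a fixed finite set of Frobenius eigenvalues. On the source, the eigenvalues are the conjugates of a fixed power of $q_w^{1/2}\mu_w(\varpi_w)$, multiplied by a root of unity of bounded order. Their degree tends to infinity with $N$. So for large $N$ all these maps vanish.

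For $w\nmid\Delta$, let $\mathcal Y'=\mathcal Y$ be the smooth model, over an extension where $A_\mu$ has good reduction. The claim follows from smooth proper base change. ∎

The height of $z_1$ and $z_2$ is the Beilinson–Bloch height, on $Y\times A_\mu\times A_\mu^\vee$, of $z_1\times A_\mu^\vee$ and $\mathrm{div}(\ell)\cdot(z_2\times A_\mu)$. Here $\ell$ is a rational section of the Poincaré bundle.

A finite local index is the intersection number of the extensions above, divided by the degree of the alteration. By the projection formula, it does not depend on the choices, and it agrees with Beilinson's index whenever that is defined. By the product formula, the sum of the local indices depends only on rational equivalence classes. Degrees are taken over $F$, and each complex place uses Green functions $-\log\|\cdot\|^2$.

### 5.4. Twisted CM cycles

Let $C$ be the derived pullback of $T(f)$ to $\mathcal X\times\mathcal X$ outside $\mathrm{Spl}$. It is a $1$-cycle, which we extend over $\mathrm{Spl}$ by closure. Its points are triples $(x_1,x_2,\gamma)$, where
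$$\gamma:\mathsf A_2\otimes E_0\to\mathsf A_1\otimes E_0$$
is a unitary quasi-isogeny, invertible outside $\mathrm{Spl}$. Such a point has weight $f(\gamma)$.

Put $s=\gamma\sigma(\gamma)^{-1}$. Its characteristic polynomial $\alpha$ is as in §4.1, so $C=\sum C_\alpha$. Since $s$ has distinct eigenvalues, the intersection is finite and transverse on the generic fibre.

Let $P$ be a good rational point. Then $P(s)^{-1}\gamma$ is $\sigma$-invariant. So it descends to a quasi-isogeny $\mathsf A_2\to\mathsf A_1$ that is invertible outside $\mathrm{Spl}$. This means that
$$x_2=x_1h\quad\text{with }h\in H(\mathbb A_{\mathrm{Spl}}),\qquad\text{and the weight is }f(P(s)h).$$
Conversely, each triple $(x_1,s,h)$ gives a point of $C_\alpha$ of this weight.

Let $\mathcal{CM}_\alpha$ be the derived cycle of pairs $(x,s)$. Étale locally, it is the derived intersection of $\mathcal X$ and $P(s)\mathcal X$ in $\mathcal Y$. By (4.1) and equivariance,
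$$\widehat{\deg}(\bar{\mathcal Q}\,|\,C_\alpha)=\widehat{\deg}\big(\bar{\mathcal Q}(\Psi_P(s,\cdot))\,|\,\mathcal{CM}_\alpha\big).\tag{5.2}$$
On the right, the function $\Psi_P(s,\cdot)$ is locally constant on $\mathcal{CM}_\alpha$ at small level.

For $v\mid\infty$, the current $S_v=T(f)^*i_*\theta_v^c(\phi_2)$ on $Y$ is exact by Proposition 5.2. Let $\mathcal G_v$ be a solution of $dd^c\mathcal G_v+S_v=0$ with conormal wave front set.

**Proposition 5.3.** *We have*
$$\mathbb I(f,\phi_1,\phi_2)=\sum_\alpha\widehat{\deg}(\bar{\mathcal Q}\,|\,C_\alpha)+\sum_{v\mid\infty}\int_X\theta_v(\phi_1)\wedge i^*\mathcal G_v .$$

*Proof.* The integrals do not depend on the choice of $\mathcal G_v$, because $i_*\theta_v(\phi_1)$ is also $dd^c$-exact. By linearity, replace $[\phi_1]$ and $[\phi_2]^c$ by morphisms $b_1$ and $b_2$. The right side is bilinear in $(b_1,b_2)$, so it is unaffected by $\mathrm{pr}$. Choose $\ell$ to avoid the finitely many generic intersection points.

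At infinity, commutativity of the star product [BGS] writes the local index as a sum of two terms. The first is $-\log\|\ell\|^2$, summed over the intersection points. The second is the integral over $z_1\times A_\mu^\vee$ of the Green current of $z_2$ against the Poincaré curvature. Integrating over $A_\mu^\vee$ and using Lemma 5.1 gives the stated integral.

Outside $\mathrm{Spl}$, the models are smooth. The local index is the degree of $\ell$ on $C$, by the projection formula.

Let $w\mid p\in\mathrm{Spl}$. Intersect the extensions of $z_1$ and $z_2$, and push the result to $\mathcal A\times\mathcal A^\vee$. It suffices to show that its support has finite special fibre. The $1$-cycle is then the closure of its generic fibre.

A point of this special fibre is the reduction of $(b_1(x_1),b_2(x_2))$, where $x_1,x_2\in X(\bar F_w)$ have Hecke translates with the same reduction in $\mathcal Y$. Then $\mathsf A_1\otimes E_0$ has, in the special fibre, a unitary quasi-automorphism $s$ with bounded denominators. One of $w_1,w_2$ is prime to $p$, so $s$ has distinct eigenvalues. The $\sigma$-invariants of $E[s]$ give $\mathsf A_1$ sufficiently many complex multiplications.

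Such pairs $(\mathsf A_1,s)$ form a scheme of finite type. At each geometric point of it, $\mathsf A_1$ is $F$-isogenous to an abelian variety defined over $\bar{\mathbb F}_p$, by Grothendieck's theorem [Oo]. Finite subgroups of étale or one-dimensional $p$-divisible groups, and of their duals, have no moduli. So $\mathsf A_1$ is itself defined over $\bar{\mathbb F}_p$.

Hence $x_1$ has only finitely many possible reductions in $\mathcal X_U$, and likewise $x_2$. The maps $b_1,b_2$ extend over $\mathcal X_U$, so the special fibre is finite. ∎

## 6. Poincaré bundles and Kudla–Rapoport divisors

For $\xi\ne0$, let $\widehat Z(\xi,\Phi)$ be the closure of $Z(\xi,\Phi)$ in $\mathcal X_U$, with Kudla's Green functions $\sum_{(u,u)=\xi}\Phi(h^{-1}u)\mathfrak g(u)$. We take $\Phi$ standard outside $\mathrm{Spl}$, so that the closure is the Kudla–Rapoport divisor there. The transition maps are flat, so $\Phi\mapsto\widehat Z(\xi,\Phi)$ is $H(\mathbb A_{\mathrm{Spl}})$-equivariant.

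**Proposition 6.1.** *Suppose that the components of $\Phi$ at $w_1$ and $w_2$ satisfy (2.4). Then for every $1$-cycle $\mathcal C$ on $\mathcal X_U$,*
$$\widehat{\deg}(\bar{\mathcal Q}(\Phi)\,|\,\mathcal C)=\sum_{\xi\neq0}\widehat{\deg}(\widehat Z(\xi,\Phi)\,|\,\mathcal C)\,\mathbf q^\xi.$$

*Proof.* We may assume that $\Phi=(h_1-1)(h_2-1)\Phi_0$, where $h_i\in\mathrm{SL}_n(F_{0,w_i})$ and $\Phi_0(0)=0$. Let $\Phi_0$ have level $U$. We construct an operator that sends $\Phi_0$ to $\Phi$ and kills every class of curvature zero at level $U$.

Let $w\mid\mathrm{Spl}$ be a place where everything is standard. Let $d_w$ be the Hecke operator of $H_w$ whose Satake transform is $\prod_j(1-a_j)$. By (2.1), $L^2(\mathbb V_w)$ is the $L^2$-space of independent pairs of rows. This space is parabolically induced from $L^2(\mathrm{GL}_2)\boxtimes\mathbf 1_{n-2}$. Since $n$ is odd, $1$ is a Satake parameter of $\mathbf 1_{n-2}$. Hence $d_w\Phi_0=0$.

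The Satake parameters of $\omega(\mu',\epsilon',\chi)$ at $w$ are $(\chi\mu'^{1-n})_w(\varpi_w)$ and the numbers $\mu'_w(\varpi_w)q_w^{j}$, with $j$ half an odd integer. The character $\chi\mu'^{1-n}$ has infinite order. So for infinitely many $w$, none of these parameters equals $1$. Thus some product $t'$ of operators $1-c_wd_w$ kills $H^1(X_U)$. It kills $\mathrm{Pic}^0(X_U)_{\mathbb C}$ and fixes $\Phi_0$.

Therefore $t'$ maps classes of curvature zero into the span of vertical divisors and locally constant Green functions.

The group $\mathrm{SL}_n(F_{0,w_i})$ acts trivially on connected components. If $w_i\nmid p$, it also acts trivially on vertical divisors above $p$. Indeed, the number of irreducible components above a given component of the smooth model is bounded independently of $U^p$, and this group has no non-trivial finite quotient. So
$$\Xi=(h_1-1)(h_2-1)t'$$
has the required properties.

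The functional $x\mapsto\widehat{\deg}(\Xi x\,|\,\mathcal C)$ thus depends only on the curvature of $x$. It is continuous for the $C^\infty$ topology on curvatures. Indeed, the $dd^c$-exact forms are a closed subspace of finite codimension, and on them the functional is a finite combination of values of the potential.

By (5.1) and Lemma 5.1, the curvatures of the series $\sum\widehat Z(\xi,\Phi_0)\mathbf q^\xi$ converge in $C^\infty$ to the curvature of $\bar{\mathcal Q}(\Phi_0)$. Apply the functional. ∎

**Corollary 6.2.** *For every good rational point $P$,*
$$\widehat{\deg}(\bar{\mathcal Q}\,|\,C_\alpha)=\sum_{v\text{ non-split}}\ \sum_{(s,u)}\mathbf q^{(u,u)}\,\lambda_v(s,u)\prod_{w\ne v,\ w\nmid\infty}O_w(s,u).$$
*Here $(s,u)$ runs over the rational orbits in $S_\alpha\times(V^{(v)}\setminus0)$. We have $\lambda_v=\mathrm{Int}_v\log q_v^2$ for $v$ inert, and $\lambda_v=\mathfrak g(u)(\zeta_s)$ for $v\mid\infty$.*

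*Proof.* Apply Proposition 6.1 to (5.2).

At a point where $\mathcal{CM}_\alpha$ meets the closure of a special divisor, $\mathsf A$ carries an action of the field $B$ and a non-zero $F$-linear map from $A_0$. So $\mathsf A$ is $F$-isogenous to $A_0^n$. The signature condition excludes this in characteristic zero and at places split in $F$. At an inert place, it forces the point to be basic.

Basic uniformization now gives the inert terms, and complex uniformization the archimedean ones. This is the decomposition of [WZ, §§9–10] and [ZZ, §7]. ∎

## 7. Local–global comparison

Let $R$ denote right translation. Call a function of $t\in\mathbb T$ *negligible* if it is a finite sum of periods
$$t\longmapsto\int_{[\mathrm U(V^{(v)})]}(R(t)\Omega)(h)\,\theta(h)\,dh.$$
Here $v\mid\infty$, $\theta$ is a theta function for $\omega$, and $\Omega$ is a smooth $K$-invariant function on the compact quotient $[\mathrm U(V^{(v)}\otimes E_0)]$.

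**Theorem 7.1.** *Let $\epsilon_0$ be the product of the signs in Proposition 4.3. Then $\mathbb J(0)=0$, and $\mathbb I(f,\phi_1,\phi_2)+\epsilon_0\mathbb J'(0)$ is negligible.*

*Proof.* Let $P$ be a good adelic point and $v\mid\infty$. Write $P_v(s)=(\gamma_1,\gamma_2)$. Using the uniformization of $X$ at $v$ by pairs $(\zeta,h_1)$, put
$$\mathcal E_{v,\alpha}(P)=\int_X\sum_{s\in S_\alpha(F_0)}\int_{H(\mathbb A_f)}f(h_1^{-1}P(s)h_2)\ \mathfrak b(s)\wedge\theta_v(\phi_1)(\zeta,h_1)\wedge\theta_v^c(\phi_2)(\gamma_2^{-1}\zeta,h_2)\,dh_2 .$$
The variety $X$ is compact and the theta forms are bounded. The forms $\mathfrak b(s)$ are locally integrable and decay rapidly in $s$. So the expression converges absolutely and is continuous in $P_\infty$. By the automorphy of $\theta^c_v$, it is unchanged if $P$ is multiplied by an element of $T(F_0)$.

*Step 1.* We claim that for every good rational $P$,
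$$\mathbb J_\alpha(P,0)=0,\qquad-\epsilon_0\mathbb J_\alpha'(P,0)=\widehat{\deg}(\bar{\mathcal Q}\,|\,C_\alpha)+\sum_{v\mid\infty}\mathcal E_{v,\alpha}(P).\tag{7.1}$$

First replace $P$ by the adelic point $P^\circ$ that has the same finite part and is standard at infinity. Each orbit in (4.2) matches a coherent space $V$, which differs from $\mathbb V$ at some place. By Proposition 4.3, every term vanishes at $z=0$. The derivative of a term vanishes unless $V=V^{(v)}$ for some $v$.

For $v$ inert, the derivatives give the terms of Corollary 6.2. For $v\mid\infty$, they give the terms of Corollary 6.2 together with
$$\sum_{(s,u)}\mathbf q^{(u,u)}\int_D\mathfrak b(s)\varphi(u)\prod_{w\nmid\infty}O_w(s,u).$$
By (5.1) and unfolding, this sum is $\mathcal E_{v,\alpha}(P^\circ)$. So (7.1) holds for $P^\circ$.

By Lemma 4.1, there are good rational points $P_j$ tending to the standard point at infinity. The identity holds for each $P_j^\circ$, and its degree term does not depend on $j$. Hence it holds for $(P/P_j)P_j^\circ$, since $P/P_j\in T(F_0)$. These points have the same finite part as $P$ and converge to $P$. By continuity, (7.1) holds for $P$.

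*Step 2.* Define a current on $Y$, at $v\mid\infty$, by the locally finite sum
$$\mathcal G_v^0(\zeta,\zeta',g)=\sum_{\gamma}\int_{H(\mathbb A_f)}f(g^{-1}\gamma h)\ \mathfrak g_D(\gamma_1^{-1}\zeta,\gamma_2^{-1}\zeta')\wedge\theta_v^c(\phi_2)(\gamma_2^{-1}\zeta',h)\,dh .$$
Here $\gamma$ runs over $\mathrm U(V^{(v)})(E_0)/\mathrm U(V^{(v)})(F_0)$.

The form $dd^c\mathcal G_v^0+S_v$ is smooth and exact. Inverting $dd^c$ by the Hecke-equivariant Green operator gives a solution $\mathcal G_v$. Its difference from $\mathcal G_v^0$ is $R(t)$ applied to a fixed smooth form. So replacing $\mathcal G_v$ by $\mathcal G_v^0$ in Proposition 5.3 makes a negligible change.

Use the representatives $\gamma=P(s)$. Then $\int_X\theta_v(\phi_1)\wedge i^*\mathcal G_v^0$ is $\sum_\alpha\mathcal E_{v,\alpha}(P)$ with $\mathfrak b+\beta$ in place of $\mathfrak b$. The contribution of $\beta$ is the period of the vector-valued function
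$$(g_1,g_2,g)\longmapsto\sum_\gamma\int f(g^{-1}\gamma h)\,\beta(g_1^{-1}\gamma_1\gamma_2^{-1}g_2)(\zeta_0)\otimes\theta_v^c(\phi_2)(\gamma_2^{-1}g_2,h)\,dh,$$
where $\zeta_0$ is the base point and forms are viewed as functions on the group. This function is smooth, because $\beta$ is Schwartz. So its contribution is negligible too. The theorem follows from (7.1) and Proposition 5.3. ∎

## 8. The proof of the height formula

The operators $R(e_k)$ commute with the archimedean group. By dominated convergence, they converge on smooth vectors, in the smooth topology, to the projection onto the $\lambda_\pi$-eigenspace.

**Lemma 8.1.** *Let $\Pi'$ be a conjugate self-dual cuspidal representation, or the base change of a discrete automorphic representation of a unitary group. If its character on $\mathbb T$ is $\lambda_\pi$, then $\Pi'=\Pi$.*

*Proof.* The two representations agree at almost all primes of degree one. Since $\Pi$ is tempered, $\Pi'$ is an isobaric sum of unitary cuspidal representations. By the bound of [LRS], the remaining unramified Euler factors of $L(s,\Pi'\times\Pi^\vee)$ converge absolutely at $s=1$. So this function has a pole at $s=1$, as $L(s,\Pi\times\Pi^\vee)$ does. Hence $\Pi'=\Pi$. If $E_0$ is split, argue on each factor. ∎

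**Lemma 8.2.** *A negligible function tends to $0$ along $t=e_k$.*

*Proof.* The limit is a period on the $\lambda_\pi$-eigenspace. Let $\pi'$ be a constituent of that space. By Lemma 8.1 and [KMSW], $\pi'_v$ lies in the Vogan packet of the trivial representation of $\mathrm U(n)\times\mathrm U(n)$.

By the local Gan–Gross–Prasad theorem [Xue], exactly one member of this packet has a non-zero invariant pairing with $\omega_v$. By our choice of $\delta$, that member is the trivial representation of the compact group. So the period vanishes on $\pi'$. ∎

Next consider $\mathcal K(g,x)=\sum_y\mathbf F(g^{-1}y\bar g,x)$, as a function of $g\in\mathrm{GL}_n(\mathbb A_E)$. It has uniform moderate growth, and it is cuspidal because $f_{w_0}$ is a cusp function. So it decays rapidly modulo $\mathbb A_{E_0}^\times$. Its constituents are distinguished by $\mathrm{GL}_n(E_0)$, hence conjugate self-dual. Replacing $f$ by $t*f$ applies $R(t)$ to $\mathcal K$.

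The function $\mathbb J(z)$ is the Asai zeta integral of $\mathcal K$. It is entire and continuous in $\mathcal K$, since at $w_1$ the Schwartz function and its Fourier transform vanish at $0$. By Lemma 8.1, along $t=e_k$ it converges locally uniformly to the zeta integral $\mathbb J_\Pi(z)$ of the $\Pi$-component.

The standard Euler factorizations of the Asai integral, the Flicker–Rallis period and the Petersson product ([Fl]; see also [LWZ]) give
$$\mathbb J_\Pi(z)=C_0\,\frac{L^\Sigma(1/2+z,\Pi,\mathrm{As}_{E/F}\otimes\mu)}{L^\Sigma(1,\pi,\mathrm{Ad})}\prod_{w\mid\Sigma}J_w(z)\prod_{v\mid\infty}J_v(z).\tag{8.1}$$
Here $C_0\neq0$ is independent of $\Pi$, and $L^\Sigma$ omits the archimedean factors. The local factors are holomorphic at $0$ by temperedness. For $w\mid\Sigma$, the value $J_w(0)$ is (2.2). For $v\mid\infty$, the factor depends only on $\Pi_v$, $\mu_v$, $\mathbf F_v$ and the Whittaker character. Changing that character multiplies it by a non-zero factor.

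**Lemma 8.3.** *We have $J_v(0)\ne0$ for $v\mid\infty$.*

*Proof.* We use an auxiliary coherent situation. Take $E_0=F_0\times F_0$. Change the CM type of $\mu$ at one place other than $v$, allowing more ramification in $\mathrm{Spl}$. Then $\mathbb V$ comes from a totally definite space $V$, and the data at $v$ are unchanged.

The standard point $P$ is now rational. Proposition 4.3(1) and (4.2) show that, for every regular triple and every $t$, the value $\mathbb J(0)$ is a fixed non-zero multiple of
$$\int_{[H]\times[H]}\sum_{\gamma\in G(F_0)}f(h_1^{-1}\gamma h_2)\,\theta(\phi_1)(h_1)\overline{\theta(\phi_2)(h_2)}\,dh_1dh_2.\tag{8.2}$$

Choose $\phi$, Gaussian at infinity, with $\theta(\phi)(1)\ne0$. Let $a$ be the Poincaré series on $[H]$ of a function that is constant at infinity, standard outside $\Sigma$, and a non-zero cusp function at $w_0,w_1,w_2$. Cusp functions with arbitrarily small support exist. For small support at $\Sigma$,
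$$\int_{[H]}a\,\bar a\,\theta(\phi)=\theta(\phi)(1)\,\|a\|^2\neq0.$$
So some constituent $\pi'$ of $a\otimes\bar a$ has a non-zero Fourier–Jacobi period. Its base change $\Pi'$ satisfies (H2), with $\Delta$ enlarged to $\Sigma$.

Project (8.2) to $\lambda_{\pi'}$. By local multiplicity one [Sun], each contributing representation gives a non-negative multiple of $\prod_wJ_w$, and $\pi'$ gives a positive multiple. By Proposition 2.2, the projection is non-zero for some regular triple. So $\mathbb J_{\Pi'}(0)\ne0$.

The $L$-function in (8.1) has no pole at $z=0$, since the global zeta integrals are holomorphic there and the local ones can be chosen non-zero. Hence $J_v(0)\neq0$. ∎

*Proof of Theorem 1.1.* Choose $K_\Delta$ by Proposition 2.2, and then $N$ by Proposition 5.2. This gives (1) and (3).

By Theorem 7.1, $\mathbb J_\Pi(0)=0$ for all regular triples. With (3), (8.1) and Lemma 8.3, this shows that the $L$-function vanishes at $1/2$. By Theorem 7.1 and Lemma 8.2, the limit $\mathbb I_\pi$ exists and equals $-\epsilon_0\mathbb J_\Pi'(0)$. Differentiating (8.1) gives (2), with
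$$C=-\epsilon_0C_0\prod_{v\mid\infty}J_v(0)\neq0.\qquad∎$$

*Proof of Theorem 1.2.* The $L$-factors at $\Sigma$ and at infinity are finite and non-zero at $1/2$. So Theorem 1.1 gives a regular triple with $\mathbb I_\pi(f,\phi_1,\phi_2)\neq0$. The proof above, applied to the sequence $e_kt$, gives
$$\lim_k\big\langle T(e_k*f)_*T(t)_*\mathrm{FJ}(\phi_1),\mathrm{FJ}^c(\phi_2)\big\rangle=\lambda_\pi(t)\,\mathbb I_\pi(f,\phi_1,\phi_2).$$
If $\lambda_\pi(t)\ne0$, the right side is non-zero. Hence $T(t)_*\mathrm{FJ}(\phi_1)\neq0$. ∎

Finally, suppose that the Abel–Jacobi map is injective. Then the Hecke algebra acts on our cycles through its semisimple action on $H^{2n-2}(Y_K)$. By Theorem 1.2, $\mathrm{FJ}(\phi_1)$ has a non-zero $\lambda_\pi$-component. By Lemma 8.1, this is the component attached to $\pi$. Thus $\mathrm{FJ}_\epsilon\neq0$, where $\epsilon$ is the collection determined by $\delta$.
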